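\documentclass[reqno,12pt]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\III}{\mathrm{III}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\row}{\operatorname{row}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Finite digraphs and flows of type $\III_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

In \cite{CT} Christensen and Thomsen found all KMS states of the generalized gauge actions on the $C^*$-algebra of a finite graph. For a strongly connected graph with more than one loop there is at most one such state, and it occurs at a single inverse temperature $\beta$. The number $\beta$ and the type of the factor generated by the state are invariants of cocycle conjugacy, and one would like to know whether they determine the action. Kishimoto raised this question in \cite{Ki2} for the quasi-free flows on the Cuntz algebra $O_2$ whose two frequencies are rationally independent and have the same sign; see also Problem LV in \cite{STW}. For these flows the factor is of type $\III_1$.

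The classification theorems for flows due to Szab\'o, \cite{Sz1}, and to Gabe and Szab\'o, \cite{GS2}, require the Rokhlin property, which rules out KMS states. Flows with KMS states have therefore been approached through their duals. In this way Bratteli and Kishimoto, \cite{BK}, classified a class of periodic flows, and Neagu, \cite{Ne}, recently answered Kishimoto's question for a generic set of frequencies.

The purpose of this paper is to classify flows with a KMS state of type $\III_1$ directly. Our main result, Theorem \ref{MAIN}, concerns flows on a unital Kirchberg algebra which have a unique $\beta$-KMS state, of type $\III_1$, and which satisfy a comparison condition. It says that \emph{for each $\beta \neq 0$ a given algebra carries at most one such flow, up to cocycle conjugacy}. This is a $C^*$-algebraic counterpart of the uniqueness of the injective factor of type $\III_1$, \cite{Co}, \cite{H1}, and it does not require the UCT.

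The comparison condition disappears from two consequences of the theorem. In Theorem \ref{GRAPH} we show that the generalized gauge actions of type $\III_1$ on all strongly connected finite graphs are classified by $\beta$ and the pointed $K_0$-group. This answers Kishimoto's question for all frequencies and all the algebras $O_n$. In Theorem \ref{STABLE} we construct a flow $\rho^{\beta}$ on $O_{\infty}$ such that \emph{any} two flows with a unique $\beta$-KMS state on the same unital Kirchberg algebra become cocycle conjugate after tensoring with $\rho^{\beta}$. The flows covered by Theorem \ref{MAIN} are exactly those among them that absorb $\rho^{\beta}$. We show also that their duals have the Rokhlin property. Szab\'o asked in \cite{Sz1} whether all trace-scaling flows have this property, and we do not settle that question in general.

The proof follows the pattern introduced by Schafhauser, \cite{Sc}, and developed in \cite{CGSTW}, with the trace replaced by a KMS state. It relies on the Connes--Haagerup theorem and on the stable uniqueness theorem of Gabe and Szab\'o, \cite{GS1}. Two things are special to the present setting. The quotient of the sequence algebra defined by the KMS state contains central copies of Cuntz algebras with prescribed frequencies. These make the quotient invisible to $KK$-theory, and combined with a Fourier expansion they turn Kirchberg's dilations into equivariant ones.

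\section{Preparations}\label{prep}

A \emph{flow} $\alpha$ on a $C^*$-algebra $A$ is a point-norm continuous action of $\R$. For $x \in A$ and $p \in \R$, set
$$
\partial_p(x) = \max_{|t| \leq 1} \left\| \alpha_t(x) - e^{ipt}x \right\| , \qquad \partial = \partial_0 .
$$
We say that $x$ has \emph{frequency} $p$ when $\partial_p(x) = 0$. Let $\alpha$ and $\gamma$ be flows on unital $C^*$-algebras $A$ and $B$. A \emph{cocycle} for $\gamma$ is a norm-continuous family of unitaries in $B$ with $w_{s+t} = w_s\gamma_s(w_t)$. A \emph{cocycle morphism} $(\pi,w)$ consists of a unital $*$-homomorphism $\pi : A \to B$ and a cocycle such that $\Ad w_t \circ \gamma_t \circ \pi = \pi \circ \alpha_t$. The flows are \emph{cocycle conjugate} when $\pi$ can be chosen to be an isomorphism.

A state $\varphi$ is \emph{$\beta$-KMS} when $\varphi(ab) = \varphi(b\alpha_{i\beta}(a))$ for all entire analytic $a,b$. Equivalently, $\varphi$ is invariant and $\varphi(a^*a) = \varphi(\alpha_{-i\beta/2}(a)\alpha_{-i\beta/2}(a)^*)$ for all entire analytic $a$. If there is only one $\beta$-KMS state, it generates a factor, \cite{BR}. A cocycle conjugacy induces a bijection between the $\beta$-KMS states which preserves the generated von Neumann algebras, cf.\ \cite{Ki1}. If two flows both have a unique $\beta$-KMS state, then so does their tensor product, because $a \mapsto \psi(a \otimes b)$ satisfies the KMS condition when $\psi$ does and $b \geq 0$.

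Fix $\beta \neq 0$.

\begin{defn}\label{def}
A flow $\alpha$ on a unital Kirchberg algebra $A$ is \emph{of type $\III_1$ at $\beta$} when it has exactly one $\beta$-KMS state $\varphi_A$, and the factor $N_A = \pi_{\varphi_A}(A)''$ is of type $\III_1$. It is \emph{regular at $\beta$} when it has in addition the following \emph{comparison} property. For every $p \in \R$ and $\epsilon > 0$ there is a $\delta > 0$ such that for every positive contraction $h \in A$ with $\varphi_A(h) < \delta$ and $\partial(h) < \delta$ there is an $x \in A$ with
\begin{equation}\label{comp}
\|x^*x - h\| < \epsilon, \qquad \|hx\| < \epsilon, \qquad \partial_p(x) < \epsilon .
\end{equation}
\end{defn}

Thus a small and almost invariant element can be moved off itself with any prescribed change of energy. The condition is modelled on the stability criterion in \cite{HR} and on property (SI) in \cite{MS}.

By replacing $\alpha_t$ with $\alpha_{\beta t}$ we can assume that $\beta = 1$, and \emph{we do so whenever $\beta$ is not mentioned}. The modular group of $\varphi_A$ is then the extension of $\alpha_{-t}$ to $N_A$.

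When $C$ is a $C^*$-algebra with a flow $\gamma$, let $\ell^{\infty}_{\gamma}(C)$ be the algebra of bounded sequences on which the coordinatewise action is norm-continuous, and set $C_{\infty} = \ell^{\infty}_{\gamma}(C)/c_0(C)$. We denote the induced flow again by $\gamma$ and identify $C$ with the constant sequences. By equicontinuity, $\partial_p(x) = \limsup_n \partial_p(x_n)$ when $x = (x_n) \in C_{\infty}$.

In the rest of this section and in the next, $\gamma$ is a flow of type $\III_1$ on $B$. Set $\|b\|_2 = \varphi_B(b^*b)^{1/2}$ for $b \in N_B$. The KMS condition implies that
\begin{equation}\label{right}
\|by\|_2 \leq \|\gamma_{-i/2}(y)\| \, \|b\|_2
\end{equation}
when $y$ is analytic. Since the analytic elements are dense in $\ell^{\infty}_{\gamma}(B)$, it follows that
$$
J = \left\{ (x_n) \in B_{\infty} : \ \lim_n \|x_n\|_2 = 0 \right\}
$$
is a closed invariant two-sided ideal. We set $Q = B_{\infty}/J$ and let $q$ be the quotient map.

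\begin{lemma}\label{reindex}
Let $S \subseteq (B_{\infty})_{\infty}$ be a separable invariant $C^*$-subalgebra. There is an equivariant $*$-homomorphism $S \to B_{\infty}$ which is the identity on $S \cap B_{\infty}$ and maps $S \cap J_{\infty}$ into $J$.
\end{lemma}
\begin{proof}
The $*$-homomorphism $\ell^{\infty}_{\gamma}(\ell^{\infty}_{\gamma}(B)) \to (B_{\infty})_{\infty}$ is onto, since convolution with functions from $L^1(\R)$ shows that its range is dense. Lift $S$ to a separable invariant $C^*$-algebra of double sequences $(x^k_n)$ in which every element of $S \cap B_{\infty}$ has a lift independent of $k$. The lifts of $0$ satisfy $\lim_k \limsup_n \|x^k_n\| = 0$, and the lifts of elements from $J_{\infty}$ satisfy $\lim_k\limsup_n \|x^k_n\|_2 = 0$. By separability we can let $k(n)$ tend to infinity so slowly that $\|x_n^{k(n)}\| \to 0$ for all the former and $\|x_n^{k(n)}\|_2 \to 0$ for all the latter. Then $(x^k_n) \mapsto (x^{k(n)}_n)$ induces the desired map.
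\end{proof}

\begin{lemma}\label{lifts}
\begin{enumerate}
\item[i)] For every separable subset of $J$ there is an invariant positive contraction $h \in J$ such that $hb = bh = b$ for all $b$ in the subset.
\item[ii)] An element of frequency $p$ in $Q$ has a lift of frequency $p$ in $B_{\infty}$.
\item[iii)] A unital, separable, nuclear and invariant $C^*$-subalgebra $A \subseteq Q$ has an equivariant unital completely positive lift $L : A \to B_{\infty}$.
\item[iv)] If $\gamma$ is regular, $h \in J$ is an invariant positive contraction and $p \in \R$, there is an $x \in J$ of frequency $p$ with $x^*x = h$ and $hx = 0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h_k \in J$ be a positive contraction which acts as a unit, up to $1/k$, on $\gamma_t(b)$ for $|t| \leq k$ and the first $k$ elements $b$ of a dense sequence in the given subset. Let $x_0$ be any lift in ii), and let $L_0$ be a unital completely positive lift in iii), obtained from the Choi--Effros theorem. Form the averages over $t \in [-k,k]$ of $\gamma_t(h_k)$, $e^{-ipt}\gamma_t(x_0)$ and $\gamma_t \circ L_0 \circ \gamma_{-t}$. The last two agree with $x_0$ and $L_0$ modulo $J$. As sequences in $k$ the averages have the required properties in $(B_{\infty})_{\infty}$, so i)--iii) follow from Lemma \ref{reindex}. For iv), apply \eqref{comp} to the coordinates of $h$.
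\end{proof}

\section{Homomorphisms into the quotient}

There is only one injective factor of type $\III_1$ with separable predual, \cite{Co}, \cite{H1}. It is an infinite tensor product of matrix algebras, and its tensor product with any injective factor is again injective of type $\III_1$. By \cite{CS} the unitary orbit of a faithful normal state on it is norm dense in the normal states.

\begin{lemma}\label{Qexist}
Let $\alpha$ be a flow on a unital, separable and simple $C^*$-algebra $A$, with a KMS state $\varphi_A$ which generates an injective factor $N_A$ of type $\III_1$. There is a unital equivariant $*$-homomorphism $A \to Q$.
\end{lemma}
\begin{proof}
By the results just quoted there are isomorphisms $\theta_n : N_A \to N_B$ with $\|\varphi_B \circ \theta_n - \varphi_A\| \to 0$. Norm convergence of faithful normal states implies pointwise strong convergence of the modular groups, cf.\ Chapter IX in \cite{Ta}. Hence
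\begin{equation}\label{mod}
\lim_n \left\| \gamma_t(\theta_n(a)) - \theta_n(\alpha_t(a)) \right\|_2 = 0
\end{equation}
for all $a \in A$ and $t \in \R$. Consider the pairs $(a,x) \in A \oplus \ell^{\infty}_{\gamma}(B)$ for which $\|\theta_n(a) - x_n\|_2$ and $\|\theta_n(a)^* - x_n^*\|_2$ tend to $0$. By \eqref{right} and \eqref{mod} they form an invariant $C^*$-algebra.

Given $a \in A$, Kaplansky's theorem provides a bounded sequence $b_n \in B$ such that $\|\theta_n(a) - b_n\|_2 + \|\theta_n(a)^* - b_n^*\|_2 \to 0$. For $f \in L^1(\R)$ the element $\int f(t)\alpha_t(a)\,dt$ and the sequence $\int f(t) \gamma_t(b_n)\,dt$ form one of our pairs, by \eqref{mod} and dominated convergence. The projection to $A$ has therefore dense range, and hence it is onto. The class of $x$ in $Q$ is determined by $a$, and this defines the homomorphism.
\end{proof}

\begin{lemma}\label{Qunique}
Let $\alpha$ be a flow of type $\III_1$ on $A$, and let $\Phi, \Psi : A \to Q$ be unital equivariant $*$-homomorphisms. There is an invariant unitary $u \in B_{\infty}$ such that $\Ad q(u) \circ \Phi = \Psi$.
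\end{lemma}
\begin{proof}
Fix a free ultrafilter $\omega$, and let $(M,\varphi^{\omega})$ be the Ocneanu ultrapower of $(N_B,\varphi_B)$. We use the following facts from Section 4 of \cite{AH}.
\begin{enumerate}
\item[a)] The modular group of $\varphi^{\omega}$, and averages over it, can be computed coordinatewise.
\item[b)] $M$ is a $\sigma$-finite factor of type $\III$ on which any two faithful normal states are unitarily conjugate.
\item[c)] $\|[v,\varphi^{\omega}]\| = \lim_{\omega}\|[v_n,\varphi_B]\|$ for $v = (v_n) \in M$, and every bounded sequence for which this limit is zero defines an element in the centralizer of $\varphi^{\omega}$.
\end{enumerate}
By \eqref{right} there is a canonical $*$-homomorphism $Q \to M$, and we first regard $\Phi$ and $\Psi$ as maps into $M$. By a) the state $\varphi^{\omega}\circ \Phi$ is KMS, so it equals $\varphi_A$. Hence $\Phi$ extends to a normal embedding of $N_A$ whose range is invariant under the modular group. By Takesaki's theorem it has a faithful normal completely positive left inverse $E_{\Phi} : M \to N_A$ with $\varphi_A \circ E_{\Phi} = \varphi^{\omega}$. The same holds for $\Psi$.

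Write $N_A$ as an infinite tensor product of matrix algebras with respect to a faithful product state $\chi$, and let $R_k$ be the product of the first $k$ factors. Then $\chi \circ E_{\Phi}$ is a product state for the decomposition $M = \Phi(R_k) \otimes (\Phi(R_k)' \cap M)$, and similarly for $\Psi$. The two embeddings of $R_k$ are unitarily conjugate, and the relative commutants are isomorphic to $M$. By b) there is therefore a unitary $v_k \in M$ such that
$$
\Ad v_k \circ \Phi|_{R_k} = \Psi|_{R_k}, \qquad \chi \circ E_{\Psi} \circ \Ad v_k = \chi \circ E_{\Phi} .
$$
Choose $d_k \in R_k$ such that $\chi_k = \chi(d_k^* \, \cdot \, d_k)$ converges to $\varphi_A$ in norm. Then $\chi_k \circ E_{\Psi} \circ \Ad v_k = \chi_k \circ E_{\Phi}$, and hence $\|[v_k,\varphi^{\omega}]\| \to 0$. By approximating $a \in A$ strongly with a bounded sequence of elements from the algebras $R_k$ we see then that $v_k\Phi(a) - \Psi(a)v_k \to 0$ strongly. By c) and a diagonal argument there is a unitary $v$ in the centralizer with $v\Phi(a) = \Psi(a)v$ for all $a \in A$.

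Write $v = e^{ih}$, where $h$ is self-adjoint and in the centralizer, and represent $h$ by self-adjoint elements $h_n \in B$ of norm at most $\pi$. By a) the averages $h_n'$ of $\gamma_t(h_n)$ over $[-T,T]$ also represent $h$, and $\partial(e^{ih'_n}) \leq \pi/T$. Let $\mathcal F \subseteq A$ be finite and $\epsilon > 0$, and fix sequences representing $\Phi(a)$ and $\Psi(a)$ for $a \in \mathcal F$. We have shown that $\omega$ contains the set of $n$ for which there is a unitary $u \in B$ with $\partial(u) < \epsilon$ and $\|u\Phi(a)_n - \Psi(a)_nu\|_2 < \epsilon$ for all $a \in \mathcal F$. Since $\omega$ was arbitrary, this set is cofinite. The lemma follows.
\end{proof}

\begin{cor}\label{central}
Let $C$ be a unital, separable, simple and nuclear $C^*$-algebra with a flow which has a unique KMS state, and let $S \subseteq Q$ be separable. There is a unital equivariant $*$-homomorphism $C \to Q$ whose range commutes with $S$.
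\end{cor}
\begin{proof}
Lemma \ref{Qexist} gives a map $\Phi : C \otimes B \to Q$, and by Lemma \ref{Qunique} we can arrange that it is the canonical embedding on $B$. Then $\Phi(C)$ commutes with $B$. Compose with the endomorphism of $Q$ given by $(x_n) \mapsto (x_{m(n)})$, where $m(n)$ increases sufficiently fast.
\end{proof}

When $p_1, \dots, p_m > 0$ and $\sum_j e^{-p_j} = 1$, the flow on $O_m$ for which the generators have frequencies $p_1,\dots,p_m$ has a unique KMS state, cf.\ \cite{CT}. Thus $Q$ contains isometries with these frequencies which commute with $S$, and whose range projections have sum $1$. If only $\sum_j e^{-p_j} < 1$, we get isometries with orthogonal ranges by adding one more frequency.

When $C$ is one of the algebras $J$, $B_{\infty}$ and $Q$, we define $KK(A,C)$ as the inductive limit of the groups $KK(A,C_0)$ over the separable invariant $C^*$-subalgebras $C_0 \subseteq C$.

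\begin{cor}\label{KK}
The map $KK(A,J) \to KK(A,B_{\infty})$ is an isomorphism for every separable nuclear $C^*$-algebra $A$.
\end{cor}
\begin{proof}
Every separable subalgebra $C_0 \subseteq Q$ commutes with a unital copy of $O_2$, so its inclusion into a larger separable subalgebra factors through $C_0 \otimes O_2$. Hence $KK^*(A,Q) = 0$. Since $A$ is nuclear, $KK(A,\,\cdot\,)$ agrees with $E$-theory and has six-term exact sequences for all extensions of separable algebras, \cite{Bl}. Pass to the limit.
\end{proof}

\section{Hilbert modules inside the ideal}

In this section $\gamma$ is a regular flow on $B$. We say that a separable invariant $C^*$-subalgebra $D \subseteq B_{\infty}$ containing $1$ is \emph{admissible} when $A = q(D)$ is a Kirchberg algebra or $\C 1$. We set $I = D \cap J$ and denote the flow on $A$ by $\alpha$. By an \emph{$I$-module} we mean a countably generated Hilbert $I$-module $X$ with a strongly continuous one-parameter group $\Gamma$ of linear maps such that $\langle \Gamma_t\xi,\Gamma_t\eta\rangle = \gamma_t(\langle \xi,\eta\rangle)$. The algebras of adjointable and compact operators are denoted by $\LL(X)$ and $\K(X)$.

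We need Kirchberg's theorem that a unital completely positive map from a unital Kirchberg algebra $A$ to itself is a pointwise limit of maps $a \mapsto s^*as$, where $s \in A$ is an isometry; see Section 6.3 in \cite{Ror}. Let $\sigma : A \to M_N$ be unital and completely positive. Choose a row $v \in M_{1,N}(A)$ with $v^*v = 1$ and a state $\psi$, and apply the theorem to $a \mapsto v\sigma(a)v^* + \psi(a)(1-vv^*)$. With $c = sv$ we get that
\begin{equation}\label{kirch}
\sigma \ \text{is a pointwise limit of maps } a \mapsto c^*ac, \ \text{where } c \in M_{1,N}(A), \ c^*c = 1 .
\end{equation}
When $A = \C 1$ the same holds with $c$ a row over $Q$.

\begin{lemma}\label{T}
Let $D$ be admissible, $X$ an $I$-module and $\theta : A \to \LL(X)$ a unital equivariant $*$-homomorphism. There is a linear map $T : X \to J$ such that
$$
T(\xi)^* d\, T(\eta) = \langle \xi, \theta(q(d))\eta \rangle, \qquad \gamma_t(T(\xi)) = T(\Gamma_t\xi)
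$$
for all $\xi,\eta \in X$, $d \in D$ and $t \in \R$.
\end{lemma}
\begin{proof}
Let $\mathcal F \subseteq A$ and $\mathcal G \subseteq X$ be finite subsets of the unit balls, and let $0 < \epsilon < 1$. We construct a linear contraction $T$ for which the first identity holds up to $3\epsilon$ when $\xi,\eta \in \mathcal G$ and $q(d) \in \mathcal F$, and the second holds up to $\epsilon\|\xi\|$ for all $\xi$ and $|t| \leq 1$. A sequence of such maps gives an exact solution with values in $J_{\infty}$, and Lemma \ref{reindex} then completes the proof.

Choose $\ell > 2$ and a smooth real function $g$, supported in $[1,\ell -1]$, with $\int g^2 = 1$ and $\int |g'|^2 \leq \epsilon^2$. Let $\mathcal F'$ and $\mathcal G'$ be the compact sets of translates of $\mathcal F$ and $\mathcal G$ by times in $[-\ell,\ell]$. Since $A$ is nuclear, its identity map is a pointwise limit of maps $a \mapsto \sum_{k,l} \sigma_0(a)_{kl}\,a_k^*a_l$, where $\sigma_0$ is a unital completely positive map into a matrix algebra and $\sum_k a_k^*a_k = 1$. There are also adjointable contractions $W : X \to I^n$ with $W^*W$ as close to $1$ as we like on a given compact set. Taking $b(\xi) = (W\theta(a_k)\xi)_k$ and $\sigma = \sigma_0 \otimes 1_n$, we obtain a linear contraction $b : X \to I^N$ and a unital completely positive map $\sigma : A \to M_N$ for which the first of the following estimates holds:
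\begin{equation}\label{approx}
\left\| b(\xi)^*\sigma(a)b(\eta) - \langle \xi,\theta(a)\eta\rangle \right\| < \epsilon, \qquad \left\| q(c)^*a\,q(c) - \sigma(a) \right\| < \epsilon
\end{equation}
for $a \in \mathcal F'$ and $\xi,\eta \in \mathcal G'$. By \eqref{kirch} there is a contraction $c \in M_{1,N}(B_{\infty})$ for which the second holds.

For a contraction $x \in J$, to be chosen later, set
$$
f_{\xi}(t) = g(t) \sum_{k=1}^N \gamma_t(c_k)\, x\, \gamma_t\left(b(\Gamma_{-t}\xi)_k\right), \qquad
\widehat f_{\xi}(j) = \ell^{-1/2}\int_0^{\ell} e^{-ip_jt}f_{\xi}(t)\, dt ,
$$
where $p_j = 2\pi j/\ell$. Then $\|f_{\xi}(t)\| \leq |g(t)|\,\|\xi\|$, and $f_{\xi}$ has a modulus of continuity which does not depend on $x$. By Fej\'er's theorem there is an $m$, \emph{independent of $x$}, such that each $f_{\xi}$, $\xi \in \mathcal G$, is uniformly within $\epsilon \ell^{-1/2}$ of a trigonometric polynomial of degree $m$. It follows that
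\begin{equation}\label{pars}
\Big\| \sum_{|j| \leq m} \widehat f_{\xi}(j)^* d\, \widehat f_{\eta}(j) - \int_0^{\ell} f_{\xi}(t)^* d\, f_{\eta}(t)\, dt \Big\| \leq \epsilon^2 \|d\|
\end{equation}
for $\xi,\eta \in \mathcal G$ and $d \in D$.

Choose $K$ so large that $\sum_{|j| \leq m} e^{p_j - K} < 1$. By Corollary \ref{central} there are elements $s_j \in B_{\infty}$, $|j| \leq m$, whose images in $Q$ commute with $A$ and are isometries with orthogonal ranges and frequencies $K - p_j$. Let $D_1$ be a separable invariant $C^*$-algebra containing $D$ and all the $c_k$ and $s_j$. By i) and iv) in Lemma \ref{lifts} we can now choose $x$ of frequency $-K$ such that $x^*x$ acts as a unit on $I$ and $(D_1 \cap J)x = 0$. For $y \in D_1$ the product $yx$ then depends only on $q(y)$, and $\|yx\| \leq \|q(y)\|$. Set
$$
T(\xi) = \sum_{|j| \leq m} s_j \widehat f_{\xi}(j) .
$$
Since $q(s_j^*ds_k) = \delta_{j,k}\,q(d)$, the element $T(\xi)^*d\,T(\eta)$ is the sum in \eqref{pars}. In particular $T$ is a contraction, by Bessel's inequality. Let $\xi,\eta \in \mathcal G$ and $a = q(d) \in \mathcal F$, where we may take $\|d\| \leq 1$. By \eqref{approx} the element $f_{\xi}(t)^*d\,f_{\eta}(t)$ is within $2\epsilon g(t)^2$ of
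$$
g(t)^2\gamma_t\left( \langle \Gamma_{-t}\xi, \theta(\alpha_{-t}(a))\Gamma_{-t}\eta\rangle \right) = g(t)^2\langle \xi,\theta(a)\eta\rangle .
$$
This gives the first estimate. Finally let $|u| \leq 1$. The frequencies of $q(s_j)$ and $x$ add up to $-p_j$, so a change of variable shows that $\gamma_u(T(\xi))$ is given by the formula for $T(\Gamma_u\xi)$ with $g$ replaced by $g(\,\cdot - u)$. By Bessel's inequality,
$$
\|\gamma_u(T(\xi)) - T(\Gamma_u\xi)\| \leq \|g(\,\cdot - u) - g\|_{L^2}\, \|\xi\| \leq \epsilon \|\xi\| . \qedhere
$$
\end{proof}

Let now $\theta : A \to \LL(X)$ be an equivariant $*$-homomorphism, not necessarily unital. We regard $X$ as a Hilbert $D$-module and let $D_X \subseteq \LL(D \oplus X)$ be the $C^*$-algebra of operators
\begin{equation}\label{matrix}
\begin{pmatrix} d & \langle \xi, \,\cdot\, \rangle \\ \eta & \theta(q(d)) + k \end{pmatrix}, \qquad d \in D, \ \xi,\eta \in X, \ k \in \K(X) .
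\end{equation}
It carries the flow $\Ad(\gamma \oplus \Gamma)$, and it is an extension of $A$ by $\K(I \oplus X)$. Define $\iota : D \to D_X$ by $\iota(d) = d \oplus \theta(q(d))$.

\begin{prop}\label{kappa}
There is an equivariant $*$-homomorphism $\kappa : D_X \to M_2(B_{\infty})$ which maps $\K(I \oplus X)$ into $M_2(J)$ and satisfies $\kappa(\iota(d)) = d \oplus 0$ for all $d \in D$. When $\theta$ is unital, $\kappa$ can be chosen as a unital map into the upper left corner $B_{\infty}$.
\end{prop}
\begin{proof}
Apply Lemma \ref{T} to $D$ and $\theta(1)X$, and to $\C 1 + I$ and $(1-\theta(1))X$. Call the resulting maps $T'$ and $T''$, and set
$$
T(\xi) = T'(\theta(1)\xi) \otimes e_{11} + T''(\xi - \theta(1)\xi) \otimes e_{21} .
$$
Identify $d \in D$ with $d \otimes e_{11}$. Then $T(\xi)^*T(\eta) = \langle \xi,\eta\rangle$ and $T(\xi)^*d\,T(\eta) = \langle \xi, \theta(q(d))\eta\rangle$. By expanding the squares of the differences we find that $T(\xi)d = T(\xi d)$ and $d\,T(\xi) = T(\theta(q(d))\xi)$. In particular $I\,T(X) = 0$, and hence $T(X)T(X) = 0$. Let $T_1$ be the $*$-homomorphism on $\K(X)$ which takes $\xi\langle \eta,\,\cdot\,\rangle$ to $T(\xi)T(\eta)^*$. The relations we have found show that the map which takes \eqref{matrix} to $d + T(\xi)^* + T(\eta) + T_1(k)$ is a $*$-homomorphism with the stated properties.
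\end{proof}

\section{Homomorphisms into the sequence algebra}

We keep the regular flow $\gamma$ on $B$. By Section 5 of \cite{Ka}, the forgetful map
\begin{equation}\label{forget}
KK^{\R}(A,I) \to KK(A,I)
\end{equation}
is an isomorphism for all flows on separable $C^*$-algebras $A$ and $I$.

\subsection{Uniqueness}

We recall the main theorem of \cite{GS1}. A cocycle representation $(\phi,\mathsf u)$ consists of a $*$-homomorphism $\phi : A \to M(I \otimes \K)$ and a strictly continuous cocycle with $\Ad \mathsf u_t \circ \gamma_t \circ \phi = \phi \circ \alpha_t$. Two of them, $(\phi,\mathsf u)$ and $(\psi,\mathsf v)$, which agree modulo $I \otimes \K$ define an element of $KK^{\R}(A,I)$. Assume that this element is zero, and that the pair is \emph{anchored}, meaning that the pair $(0,\mathsf u), (0,\mathsf v)$ is homotopic to a degenerate pair. The theorem provides a cocycle representation $(\theta,\mathsf y)$ and unitaries $u_n \in 1 + M_2(I \otimes \K)$ such that
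$$
u_n(\phi(a) \oplus \theta(a))u_n^* \to \psi(a) \oplus \theta(a), \qquad u_n(\mathsf u_t \oplus \mathsf y_t)\gamma_t(u_n)^* \to \mathsf v_t \oplus \mathsf y_t
$$
in norm, for all $a \in A$ and uniformly for $t$ in compact sets.

\begin{lemma}\label{modJ}
Let $\alpha$ be a flow on $A$, which is either a unital Kirchberg algebra or $\C$. Let $(\Phi,1)$ and $(\Psi,w)$ be cocycle morphisms from $A$ to $B_{\infty}$ which agree modulo $J$, and assume that $[\Phi] = [\Psi]$ in $KK(A,B_{\infty})$. There is a unitary $u \in 1 + J$ such that $\Ad u \circ \Phi = \Psi$ and $u\gamma_t(u)^* = w_t$ for all $t$.
\end{lemma}
\begin{proof}
Choose an admissible algebra $D = \Phi(A) + I$ which contains $\Psi(A)$ and all $w_t$. By Corollary \ref{KK} we can take $I$ so large that the pair $(\Phi,\Psi)$ represents $0$ in $KK(A,I)$. Consider the cocycle representations
$$
(\Phi \oplus 0 \oplus 0, \ 1 \oplus w \oplus 1), \qquad (\Psi \oplus 0 \oplus 0, \ w \oplus 1 \oplus 1)
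$$
on $I \oplus I \oplus \ell^2(I)$. A rotation in the first two coordinates shows that they form an anchored pair, and by \eqref{forget} its class is zero. Let $(\theta,\mathsf y)$ and $u_n$ be as above, and let $X = \theta(1)\ell^2(I)$ with the action $\Gamma_t = \mathsf y_t\gamma_t$. The unitaries $u_n$ commute asymptotically with the image of $1 \in A$, which is the projection onto $I \oplus X$. After compression and polar decomposition we get unitaries $v_n \in 1 + \K(I \oplus X) \subseteq D_X$ such that
$$
v_n\iota(\Phi(a))v_n^* \to \iota(\Psi(a)), \qquad v_n \Ad(\gamma \oplus \Gamma)_t(v_n)^* \to \iota(w_t) ,
$$
the latter uniformly on compact sets. With $\kappa$ from Proposition \ref{kappa}, the sequence $(\kappa(v_n))$ is therefore a unitary in $1 + J_{\infty}$ which satisfies the two identities. Apply Lemma \ref{reindex}.
\end{proof}

The case $A = \C$ says that \emph{every cocycle in $1 + J$ has the form $u\gamma_t(u)^*$}. By combining the lemma with Lemma \ref{Qunique} we obtain the following.

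\begin{thm}\label{unique}
Let $\alpha$ be a flow of type $\III_1$ on $A$. Two unital equivariant $*$-homomorphisms $A \to B_{\infty}$ with the same class in $KK(A,B_{\infty})$ are conjugate by an invariant unitary in $B_{\infty}$.
\end{thm}

\subsection{Existence}

Let $\alpha$ be a flow of type $\III_1$ on $A$. By Lemma \ref{Qexist} we can identify $A$ with an invariant subalgebra of $Q$, and we fix a lift $L : A \to B_{\infty}$ as in iii) of Lemma \ref{lifts}. The next proof uses a long direct sum along a homotopy, a device which is familiar from \cite{Vo}.

\begin{lemma}\label{split}
There is an equivariant $*$-homomorphism $\Phi_0 : A \to M_2(B_{\infty})$ which agrees with $L \oplus 0$ modulo $M_2(J)$.
\end{lemma}
\begin{proof}
Set $p = \log 2$. By Corollary \ref{central} and Lemma \ref{lifts} there is a row $s = (s_1,s_2)$ of elements of frequency $p$ in $B_{\infty}$ whose images in $Q$ satisfy the Cuntz relations and commute with $A$. Since $s^*s$ is invariant, we can arrange by functional calculus that $\|s\| \leq 1$. Let $I = J \cap C^*(L(A),s_1,s_2)$ and $D = L(A) + I$.

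By a \emph{pair} we mean an $I$-module $X$ together with an equivariant linear map $A \to \LL(X)$. Two pairs are isomorphic when an equivariant unitary intertwines the maps modulo compact operators. A pair is \emph{split} when it is isomorphic to one whose map is a $*$-homomorphism. When $\mathbf x$ is a pair, $\mathbf x(u)$ denotes the pair obtained by multiplying $\Gamma_t$ by $e^{-iut}$.

Let $\mathbf z = (I,L)$. The Stinespring module $A \otimes_L D$ has the form $D \oplus Y$, and $Y$ is an $I$-module because $L$ is multiplicative modulo $I$. The equivariant representation $\pi$ of $A$ on $D \oplus Y$ agrees with $L \oplus \psi$ modulo $\K(I \oplus Y)$, where $\psi$ is the compression of $\pi$ to $Y$. Set $\mathbf y = (Y,\psi)$. Then $\mathbf z \oplus \mathbf y$ is split. The unitary
$$
\begin{pmatrix} s & (1-ss^*)^{1/2} \\ -(1-s^*s)^{1/2} & s^* \end{pmatrix} : \ I^2 \oplus I \to I \oplus I^2
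$$
shows that $\mathbf z \oplus \mathbf z \oplus \mathbf o_1 \simeq \mathbf z(p) \oplus \mathbf o_2$, where $\mathbf o_1 = (I,0)(p)$ and $\mathbf o_2 = (I^2,0)$. For every $n$ we have therefore
\begin{equation}\label{chain}
\mathbf y \oplus \mathbf o_2 \oplus \bigoplus_{k=1}^n (\mathbf z \oplus \mathbf y)\left(\tfrac{kp}{n}\right) \ \simeq \ (\mathbf z \oplus \mathbf y) \oplus \mathbf o_1 \oplus \bigoplus_{k=0}^{n-1} \left( \mathbf z\left(\tfrac{kp}{n}\right) \oplus \mathbf y\left(\tfrac{(k+1)p}{n}\right) \right) .
\end{equation}
The left-hand side is isomorphic to $\mathbf y \oplus (Z,\tau)$, where $\tau$ is a $*$-homomorphism. Set $X = Y \oplus Z$ and let $\Gamma$ be its action. The right-hand side becomes split when the action on its last $n$ copies of $Y$ is multiplied by $e^{ipt/n}$. Hence $X$ has a second action $\Gamma'$, with $\|\Gamma'_t\Gamma_{-t} - 1\| \leq p|t|/n$, and there is a $\Gamma'$-equivariant $*$-homomorphism $\theta : A \to \LL(X)$ which agrees with $\psi \oplus \tau$ modulo $\K(X)$.

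Form $D_X$ and $\kappa$ from $\Gamma'$ and $\theta$. The $*$-homomorphism $\pi \oplus \tau$ agrees with $\iota \circ L$ modulo $\K(I \oplus X)$, so it takes values in $D_X$. Then $\Phi_n = \kappa \circ (\pi \oplus \tau)$ agrees with $L \oplus 0$ modulo $M_2(J)$. Since $\pi \oplus \tau$ is equivariant for $\gamma \oplus \Gamma$,
$$
\|\gamma_t(\Phi_n(a)) - \Phi_n(\alpha_t(a))\| \leq 2p|t|\,\|a\|/n .
$$
Apply Lemma \ref{reindex} to the matrix entries of the sequence $(\Phi_n)$.
\end{proof}

\begin{thm}\label{exist}
Let $\alpha$ be a flow of type $\III_1$ on $A$, and let $\lambda \in KK(A,B_{\infty})$ satisfy $\lambda_*[1] = [1]$ in $K_0(B_{\infty})$. There is a unital equivariant $*$-homomorphism $\Phi : A \to B_{\infty}$ with $[\Phi] = \lambda$.
\end{thm}
\begin{proof}
Take $\Phi_0$ from Lemma \ref{split} and set $P = \Phi_0(1)$. By Corollary \ref{KK} there are an admissible algebra $D = L(A) + I$ with $\Phi_0(A) \subseteq M_2(D)$ and an element $\nu \in KK(A,I)$ which is mapped to $\lambda - [\Phi_0]$. The element
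\begin{equation}\label{index}
[P] - [e_{11}] + \nu_*[1] \ \in \ K_0(I)
\end{equation}
vanishes in $K_0(B_{\infty})$. By the same corollary we can enlarge $I$ so that it is zero.

By \eqref{forget} we can represent $\nu$ by an equivariant Kasparov cycle. This consists of $I$-modules $X_0,X_1$ with unital equivariant representations $\theta_0,\theta_1$ of $A$, and an operator $H : X_0 \to X_1$. Modulo compact operators $H$ is an invariant unitary intertwiner, and the flow is norm-continuous on $H$. Consider
$$
H' = e_{11}P \oplus H : \ PD^2 \oplus X_0 \to D \oplus X_1 .
$$
Its restriction $PI^2 \oplus X_0 \to I \oplus X_1$ is unitary modulo compact operators, and its index is \eqref{index}.

Add the degenerate cycle given by infinitely many copies of the GNS representation of $\varphi_A$, tensored with $I$. By Kasparov's stabilization theorem the restriction of $H'$ then defines a unitary in the corona algebra of $I \otimes \K$, with trivial class in $K_1$. After adding finitely many further copies of the degenerate cycle this unitary is homotopic to $1$, and so it lifts. We may therefore assume that there is a unitary $U : PD^2 \oplus X_0 \to D \oplus X_1$ with $U - H' \in \K(PI^2 \oplus X_0, I \oplus X_1)$.

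Let $\Gamma^0$ and $\Gamma^1$ be the actions on the domain and range of $U$, and set
$$
\Theta = \Ad U \circ (\Phi_0 \oplus \theta_0), \qquad W_t = U\Gamma^0_tU^*\Gamma^1_{-t} .
$$
Modulo $\K(I \oplus X_1)$ these agree with $\iota \circ L$ and $1$, and $(\Theta,W)$ is a cocycle morphism into $D_{X_1}$. Take a unital $\kappa$ from Proposition \ref{kappa}. By Lemma \ref{modJ} there is a unitary $u \in B_{\infty}$ with $\kappa(W_t) = u\gamma_t(u)^*$. Then $\Phi = \Ad u^* \circ \kappa \circ \Theta$ is unital and equivariant.

It remains to find its class. The inclusion $I \to \K(I \oplus X_1)$ is a $KK$-equivalence, so by the five lemma $[\Theta] = \iota_*(\zeta)$ for some $\zeta \in KK(A,D)$. Since $\kappa \circ \iota$ is the inclusion of $D$, the class $[\Phi]$ is the image of $\zeta$. The identity representation of $D_{X_1}$ on $D \oplus X_1$ and the representation $0 \oplus \theta_1$ of its quotient $A$ agree modulo $\K(D \oplus X_1)$. They define an element of $KK(D_{X_1},D)$ which is a left inverse of $[\iota]$. Hence $\zeta$ is the class of the pair $(\Theta, 0 \oplus \theta_1)$. This is the class of the cycle with representations $\Phi_0 \oplus \theta_0$ and $0 \oplus \theta_1$ and operator $U$. As an operator between Hilbert $D$-modules, $U$ is a compact perturbation of $0 \oplus H$. Thus $\zeta = [\Phi_0] + \nu$, and $[\Phi] = \lambda$.
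\end{proof}

\section{The classification of regular flows}

\begin{lemma}\label{honest}
Let $\alpha$ be a flow of type $\III_1$ on $A$ and $\gamma$ a regular flow on $B$. Let $\lambda \in KK(A,B)$ satisfy $\lambda_*[1] = [1]$. There is a cocycle morphism $(\pi,w)$ from $A$ to $B$ such that $[\pi]$ and $\lambda$ have the same image in $KK(A,B_{\infty})$, and such that $w_t = U\gamma_t(U)^*$ for a unitary $U \in B_{\infty}$.
\end{lemma}
\begin{proof}
By Theorem \ref{exist} the image of $\lambda$ is the class of a unital equivariant $*$-homomorphism $\Phi : A \to B_{\infty}$. Lift it to a unital completely positive map $(\Phi_n) : A \to \ell^{\infty}_{\gamma}(B)$. When $m(n) \to \infty$, the endomorphism $(x_n) \mapsto (x_{m(n)})$ of $B_{\infty}$ fixes $B$, so $(\Phi_{m(n)})$ has the same class as $\Phi$. By Theorem \ref{unique} all these homomorphisms are conjugate by invariant unitaries.

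It follows that for every finite set $\mathcal F \subseteq A$, every $\epsilon > 0$ and all sufficiently large $n$ and $n'$ there is a unitary $u \in B$ with $\partial(u) < \epsilon$ and $\|u\Phi_{n'}(a)u^* - \Phi_n(a)\| < \epsilon$ for $a \in \mathcal F$. Choose increasing finite sets $\mathcal F_k$ with dense union, and then numbers $n_1 < n_2 < \cdots$ and unitaries $u_k$ such that
$$
\partial(u_k) < 2^{-k}, \qquad \|u_k\Phi_{n_{k+1}}(a)u_k^* - \Phi_{n_k}(a)\| < 2^{-k}, \quad a \in \mathcal F_k .
$$
Set $U_k = u_1 \cdots u_{k-1}$. The limits $\pi(a) = \lim_k U_k\Phi_{n_k}(a)U_k^*$ and $w_t = \lim_k U_k\gamma_t(U_k)^*$ exist, the latter uniformly on compact sets. Together with $U = (U_k) \in B_{\infty}$ they have the stated properties.
\end{proof}

A cocycle morphism $(\pi,w)$ from $A$ to itself is \emph{approximately inner} when there are unitaries $v_n \in A$ such that $\Ad v_n \to \pi$ pointwise and $v_n\alpha_t(v_n)^* \to w_t$ uniformly on compact sets. By Theorem C in \cite{Sz2}, two flows on separable unital $C^*$-algebras are cocycle conjugate if there are cocycle morphisms in both directions whose two compositions are approximately inner. We can now prove the main result.

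\begin{thm}\label{MAIN}
Let $\beta \neq 0$, and let $\alpha$ and $\gamma$ be flows on the unital Kirchberg algebras $A$ and $B$ which are both regular at $\beta$. Then $\alpha$ and $\gamma$ are cocycle conjugate if and only if $A \simeq B$.
\end{thm}
\begin{proof}
Let $\lambda \in KK(A,B)$ be the class of an isomorphism. Lemma \ref{honest}, applied to $\lambda$ and $\lambda^{-1}$, gives cocycle morphisms $(\pi,w)$ and $(\pi',w')$ together with unitaries $U \in B_{\infty}$ and $U' \in A_{\infty}$. Since $w'$ is norm-continuous, $\pi'$ induces a $*$-homomorphism $B_{\infty} \to A_{\infty}$. The elements $[\pi' \circ \pi]$, $[\pi'] \circ \lambda$ and $\lambda^{-1} \circ \lambda$ have therefore the same image in $KK(A,A_{\infty})$.

The cocycle of the composition is $\pi'(w_t)w'_t = Z\alpha_t(Z)^*$, where $Z = \pi'(U)U'$. Hence $\Ad Z^* \circ \pi' \circ \pi : A \to A_{\infty}$ is equivariant, and it has the class of the inclusion. By Theorem \ref{unique} it equals $\Ad u$ for an invariant unitary $u \in A_{\infty}$. A sequence of unitaries representing $Zu$ shows that the composition is approximately inner. By symmetry the same holds for the other composition, so the flows are cocycle conjugate. The converse is trivial.
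\end{proof}

\begin{cor}\label{rokhlin}
When $\alpha$ is regular, the dual flow on $A \rtimes_{\alpha} \R$ has the Rokhlin property.
\end{cor}
\begin{proof}
Let $p \in \R$. Since $\alpha_p$ is equivariant and homotopic to the identity, Theorem \ref{unique} gives unitaries $u_n \in A$ with $\partial(u_n) \to 0$ and $\Ad u_n \to \alpha_p$. Let $\lambda_t$ be the canonical unitaries in the multiplier algebra of $A \rtimes_{\alpha}\R$. The unitaries $u_n^*\lambda_p$ commute asymptotically with the crossed product, and the dual flow acts on them by the character associated to $p$. This is the Rokhlin property, cf.\ \cite{CNS}.
\end{proof}

\section{Generalized gauge actions}

We use the notation from \cite{CT}. Let $G$ be a finite directed graph with vertex set $V$ and edge set $E$. We assume that $G$ is strongly connected and \emph{non-circular}, meaning that it contains more than a single loop. The algebra $C^*(G)$ is generated by projections $P_v$ and partial isometries $S_e$ with $S_e^*S_e = P_{r(e)}$ and $P_v = \sum_{s(e) = v}S_eS_e^*$. It is a unital Kirchberg algebra in the UCT class. A function $F : E \to \R$ defines the generalized gauge action $\alpha^F$, for which $S_e$ has frequency $F(e)$. We extend $F$ additively to finite paths.

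By \cite{CT} the flow $\alpha^F$ has a KMS state at some inverse temperature if and only if $F$ is strictly positive on all loops or strictly negative on all loops. In that case the state is unique, and its inverse temperature is the number $\beta_F \neq 0$ for which the matrix with entries $\sum_{s(e) = v, r(e) = w} e^{-\beta_F F(e)}$ has spectral radius $1$. We say that $F$ is \emph{dense} when its values on loops generate a dense subgroup of $\R$.

Assume that $\alpha^F$ has a KMS state. After replacing $F$ by $\beta_FF$ we have $\beta_F = 1$, and $F - c$ is positive on all loops for some constant $c > 0$. Let $k(v)$ be the minimum of $F - c$ over the paths ending at $v$. Then $F(e) + k(s(e)) - k(r(e)) \geq c$ for every edge $e$, and this change of $F$ amounts to a perturbation of $\alpha^F$ by the cocycle $\sum_v e^{itk(v)}P_v$. So we may assume that $F > 0$. By \cite{Ok}, see also \cite{Th}, the factor is of type $\III_1$ if and only if $F$ is dense.

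In the next two results we assume that $F > 0$, that $\beta_F = 1$ and that $F$ is dense. The KMS state $\varphi$ satisfies $\varphi(S_{\mu}S_{\mu}^*) = e^{-F(\mu)}\varphi(P_{r(\mu)})$, and $\varphi(P_v) > 0$ for all $v$. Let $F_-$ and $F_+$ be the least and the greatest value of $F$ on $E$. For $L > 0$, let $\mathcal M(L)$ be the set of paths $\mu$ with $F(\mu) \geq L$ whose proper initial segments all have weight less than $L$. Then
$$
\sum_{\mu \in \mathcal M(L)} S_{\mu}S_{\mu}^* = 1, \qquad L \leq F(\mu) < L + F_+ \ \text{ for } \mu \in \mathcal M(L) .
$$

\begin{lemma}\label{count}
Let $\nu$ be a finite path, $v \in V$ and $\eta > 0$. There is a $c > 0$ such that, for all large $L$, there are at least $ce^L$ paths which begin with $\nu$, end at $v$ and have weight in $[L,L+\eta[$.
\end{lemma}
\begin{proof}
The weights of the loops at a fixed vertex form a semigroup which generates a dense group. It contains therefore two numbers whose difference lies in $]0,\eta[$, and hence it meets every interval of length $\eta$ sufficiently far to the right. Since $G$ is strongly connected, there is a $K$ such that any vertex is joined to $v$ by a path with weight in any given interval of length $\eta$ in $[K,\infty[$.

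Each path in $\mathcal M(L - K - F_+)$ which begins with $\nu$ can thus be extended to a path of the required kind, and different paths have different extensions. For large $L$ the projections of these paths have sum $S_{\nu}S_{\nu}^*$, so there are at least $\varphi(S_{\nu}S_{\nu}^*)e^{L-K-F_+}$ of them.
\end{proof}

\begin{prop}\label{graphreg}
The flow $\alpha^F$ is regular.
\end{prop}
\begin{proof}
Let $p \in \R$ and $0 < \epsilon < 1$. Fix $\eta > 0$ with $3\eta < \min\{\epsilon,F_-\}$, and set $m = \#V \cdot \lceil F_+/\eta \rceil$. For every $L$ we divide $\mathcal M(L)$ into sets $\mathcal M_1,\dots,\mathcal M_m$, possibly empty, such that the paths in $\mathcal M_i$ end at the same vertex $v_i$ and have weights in an interval $[L_i,L_i + \eta[$, where $L \leq L_i \leq L + F_+$.

Since $G$ is non-circular there are paths $\nu_1,\dots,\nu_m$, none of which is an initial segment of another. Let $\mathcal N_i$ be the set of paths which begin with $\nu_i$, end at $v_i$ and have weight in $[L_i + p, L_i + p + \eta[$. The projections $S_{\mu}S_{\mu}^*$, $\mu \in \bigcup_i \mathcal N_i$, are mutually orthogonal because $\eta < F_-$. By Lemma \ref{count} there is a $c > 0$ such that $\#\mathcal N_i \geq ce^L$ for all $i$ and all large $L$.

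Let $h$ be a positive contraction with $\varphi(h) < \delta$ and $\partial(h) < \delta$. We write $o(1)$ for quantities that tend to $0$ with $\delta$, uniformly in $h$. Approximate $h^{1/2}$ by a linear combination of elements $S_{\mu}S_{\nu}^*$, and convolve with a probability density whose Fourier transform is supported in $[-\eta,\eta]$. This gives a self-adjoint contraction $y$ with $\|y - h^{1/2}\| = o(1)$ which is a finite linear combination of elements $S_{\mu}S_{\nu}^*$ with $|F(\mu) - F(\nu)| \leq \eta$. Note that $\varphi(y^2) = o(1)$ and $\partial(y) = o(1)$.

Take $L$ so large that $\#\mathcal N_i \geq ce^L$, and that the paths in $\mathcal M_i$ and $\mathcal N_i$ are longer than all paths occurring in $y^2$. Let $\mu$ and $\nu$ both belong to $\mathcal M_i$, or both to $\mathcal N_i$. Then $S_{\mu}^*y^2S_{\nu}$ is a linear combination of elements $S_{\zeta}$ and $S_{\zeta}^*$ with $F(\zeta) \leq 3\eta < F_-$. Such a path $\zeta$ has length $0$, so $S_{\mu}^*y^2S_{\nu}$ is a scalar multiple of $P_{v_i}$. These scalars form positive matrices $Y_i$ over $\mathcal M_i$ and $Y_i'$ over $\mathcal N_i$. Since the projections $S_{\mu}S_{\mu}^*$ are invariant,
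$$
\sum_{\mu \in \mathcal M_i} (Y_i)_{\mu\mu}\, e^{-F(\mu)}\varphi(P_{v_i}) = \sum_{\mu \in \mathcal M_i} \varphi(S_{\mu}S_{\mu}^*y^2S_{\mu}S_{\mu}^*) \leq \varphi(y^2) ,
$$
and similarly for $Y_i'$. Both matrices have therefore trace $o(1)e^L$, and so they have only $o(1)e^L$ eigenvalues greater than $\eta^2/m$.

Hence, when $\delta$ is small enough, there is a partial isometry $w^i : \ell^2(\mathcal M_i) \to \ell^2(\mathcal N_i)$ whose initial space is the spectral subspace of $Y_i$ for $]\eta^2/m,\infty[$, and whose range lies in the spectral subspace of $Y_i'$ for $[0,\eta^2/m]$. The element
$$
W = \sum_{i=1}^m \ \sum_{\nu \in \mathcal N_i, \ \mu \in \mathcal M_i} w^i_{\nu\mu}S_{\nu}S_{\mu}^*
$$
is a partial isometry. By adding the contributions from the $m$ blocks we find that
$$
\|y(1-W^*W)y\| \leq \eta^2, \qquad \|yWW^*y\| \leq \eta^2 .
$$
Furthermore $\alpha^F_t(W) = e^{ipt}e^{itk'}We^{-itk}$, where $k = \sum_i\sum_{\mu \in \mathcal M_i}(F(\mu) - L_i)S_{\mu}S_{\mu}^*$ and $k' = \sum_i\sum_{\nu \in \mathcal N_i}(F(\nu) - L_i - p)S_{\nu}S_{\nu}^*$ have norm at most $\eta$. Thus $x = Wy$ satisfies
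$$
\|x^*x - h\| \leq \eta^2 + o(1), \qquad \|hx\| \leq \eta + o(1), \qquad \partial_p(x) \leq 2\eta + o(1) .
$$
This gives \eqref{comp} when $\delta$ is small.
\end{proof}

\begin{thm}\label{GRAPH}
Let $G$ and $G'$ be finite, strongly connected and non-circular graphs. Let $\alpha^F$ and $\alpha^{F'}$ be generalized gauge actions on $C^*(G)$ and $C^*(G')$, each with a KMS state at some inverse temperature, and assume that $F$ is dense. Then $\alpha^F$ and $\alpha^{F'}$ are cocycle conjugate if and only if
\begin{enumerate}
\item[$\bullet$] $F'$ is dense,
\item[$\bullet$] $\beta_F = \beta_{F'}$, and
\item[$\bullet$] $(K_0(C^*(G)),[1]) \simeq (K_0(C^*(G')),[1])$.
\end{enumerate}
The dual flow of $\alpha^F$ has the Rokhlin property.
\end{thm}
\begin{proof}
The conditions are necessary because the inverse temperature and the factor are invariants of cocycle conjugacy. The group $K_1(C^*(G))$ is free of the same rank as $K_0(C^*(G))$, so the third condition implies that $C^*(G) \simeq C^*(G')$ by the Kirchberg--Phillips theorem, \cite{Ror}. After the reductions made before Lemma \ref{count}, the rest follows from Proposition \ref{graphreg}, Theorem \ref{MAIN} and Corollary \ref{rokhlin}.
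\end{proof}

The graphs with one vertex give the answer to Kishimoto's question.

\begin{cor}\label{cuntz}
Let $2 \leq n < \infty$. Consider the quasi-free flows on $O_n$ whose frequencies $p_1,\dots,p_n$ are all positive or all negative, and generate a dense subgroup of $\R$. The number $\beta$ determined by $\sum_j e^{-\beta p_j} = 1$ is a complete invariant for cocycle conjugacy of these flows.
\end{cor}

In particular, for fixed $n$ their crossed products are all isomorphic. For $n = 2$ and generic frequencies the crossed product is known to be the stabilized Razak--Jacelon algebra, cf.\ \cite{Rob}, so this holds for all the frequencies in the corollary.

\section{Including flows that are not regular}

We shall show that every flow with a unique KMS state on a unital, separable, simple and nuclear $C^*$-algebra becomes regular after tensoring with a fixed flow on $O_{\infty}$.

Let $\alpha$ be a flow on a unital $C^*$-algebra $A$. Let $\mathcal A$ be the algebra of elements which are analytic in an open strip containing $|\operatorname{Im} z| \leq 1/2$, and write $y^{\flat} = \alpha_{-i/2}(y)$ for $y \in \mathcal A$. By a \emph{family} we mean a finite sequence $y = (y_j)$ in $\mathcal A$, and we set
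$$
\col(y) = \sum_j y_j^*y_j, \qquad \row(y) = \sum_j y_j^{\flat}y_j^{\flat *} .
$$
The first lemma is a KMS version of a result on traces by Cuntz and Pedersen, \cite{CP}. Its proof is in the spirit of the theory of passive states, \cite{PW}.

\begin{lemma}\label{CP}
Assume that $\alpha$ has a unique KMS state $\varphi$. For every $a \geq 0$ in $A$ and every $\epsilon > 0$ there is a family $y$ with $\|\col(y) - a\| < \epsilon$ and $\row(y) \leq \varphi(a) + \epsilon$.
\end{lemma}
\begin{proof}
The pairs $(\col(y),\row(y) + b)$ with $b \geq 0$ form a convex cone, and it suffices to show that its closure contains $(a,\varphi(a)1)$. If it does not, there are self-adjoint functionals $\psi_1$ and $\psi$ such that $\psi \geq 0$, $\psi_1(a) > \varphi(a)\psi(1)$ and
\begin{equation}\label{dom}
\psi_1(y^*y) \leq \psi(y^{\flat}y^{\flat *}), \qquad y \in \mathcal A .
\end{equation}
By compactness we may assume that $\psi(1)$ is minimal among the positive functionals satisfying \eqref{dom}. When $x$ is a family with $\col(x) = 1$, the functional $\sum_j\psi(x_j^{\flat} \,\cdot\, x_j^{\flat *})$ satisfies \eqref{dom} too. Hence
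\begin{equation}\label{passive}
\psi(\row(x)) \geq \psi(1) \quad \text{whenever } \col(x) = 1 .
\end{equation}
Apply this to the single element $e^{isb}$, where $b$ is self-adjoint and entire analytic, and differentiate at $s = 0$. This gives $\psi(\alpha_{-i/2}(b)) = \psi(\alpha_{i/2}(b))$, and by linearity the same holds for all entire analytic $b$. The entire function $z \mapsto \psi(\alpha_z(b))$ has therefore period $i$. It is bounded, and hence constant. Thus $\psi$ is invariant.

Next apply \eqref{passive} to the family $((1-sb^*b)^{1/2}, s^{1/2}b)$, where $b$ is entire analytic and $s > 0$ is small. The terms of first order in $s$ give $\psi(b^{\flat}b^{\flat *}) \geq \psi(b^*b)$. Replacing $b$ by $b^{\flat *}$ gives the opposite inequality. So $\psi$ satisfies the KMS condition, and $\psi = \psi(1)\varphi$. Now \eqref{dom} shows that $\psi_1 \leq \psi(1)\varphi$, a contradiction.
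\end{proof}

\begin{lemma}\label{off}
Assume that $\alpha$ is of type $\III_1$, and let $h \in A$ be a positive contraction with $\varphi_A(h) < \delta$. There is a family $y$ such that
$$
\|\col(y) - h\| < \delta, \qquad \sum_j y_j^*hy_j \leq 2\delta, \qquad \row(y) \leq 2\delta .
$$
\end{lemma}
\begin{proof}
It suffices to find, for every $\eta > 0$, a family $x$ with
\begin{equation}\label{dix}
\|\col(x) - 1\| < \eta, \qquad \sum_j x_j^*hx_j \leq \delta + \eta, \qquad \row(x) \leq 2 .
\end{equation}
Indeed, Lemma \ref{CP} gives a family $z$ with $\|\col(z) - h\| < \eta$ and $\row(z) \leq \delta$, and for small $\eta$ the products $x_jz_k$ form the required family.

Apply Corollary \ref{central} with $B = A$ and $C = A^{\otimes n}$. By Lemma \ref{Qunique} each of the $n$ tensor factors is conjugate to the canonical copy of $A$ in $Q$. All limit states restrict to $\varphi_A^{\otimes n}$ on $C$, and in this state the average of the $n$ copies of $h$ has variance at most $1/n$. There are therefore unitaries $u_{n,1},\dots,u_{n,n} \in A$ with $\partial(u_{n,j}) < 1/n$ such that
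$$
b_n = \frac1n \sum_j u_{n,j}^*hu_{n,j} - \varphi_A(h)1
$$
satisfies $\|b_n\|_2^2 < 2/n$. Then $(b_n) \in J$. By Lemma \ref{lifts} there are positive contractions $k_n \in A$ for which $\partial(k_n)$, $\varphi_A(k_n)$ and $\|(1-k_n)b_n\|$ tend to $0$. Let $x_{n,j}$ be $n^{-1/2}$ times the convolution of $u_{n,j}(1-k_n)^{1/2}$ with a fixed Gaussian density. Up to errors which tend to $0$ with $1/n$, the family $(x_{n,j})_j$ satisfies
$$
\col = 1 - k_n, \qquad \sum_j x_{n,j}^*hx_{n,j} \leq \delta(1-k_n), \qquad \row \leq 1 .
$$

Since $(\delta - h)_+ \neq 0$ and $A$ is purely infinite and simple, there is an isometry $c_0 \in A$ with $c_0^*hc_0 \leq \delta$. Fix $c \in \mathcal A$ close to $c_0$. By Lemma \ref{CP} there are families $z^n$ with $\|\col(z^n) - k_n\| \to 0$ and $\|\row(z^n)\| \to 0$. For large $n$ the elements $x_{n,j}$ and $cz^n_l$ together form a family satisfying \eqref{dix}.
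\end{proof}

In the next proof we assemble a family into one element by means of free unitaries. This idea comes from Haagerup's work on quasitraces, \cite{H2}.

\begin{prop}\label{absorb}
Let $\alpha$ be a flow of type $\III_1$ on $A$. Assume that there are a regular flow on an algebra $B$ and a unital equivariant $*$-homomorphism $B \to A_{\infty} \cap A'$. Then $\alpha$ is regular.
\end{prop}
\begin{proof}
Fix $p \in \R$, and let $h$ be a positive contraction with $\varphi_A(h) < \delta$ and $\partial(h) < \delta$. We use $o(1)$ as before, and we write $\sigma$ for the product flow on the tensor products below.

Take $y$ from Lemma \ref{off}. Set $g(t) = (\delta/2\pi)^{1/4}e^{-\delta t^2/4}$ and
$$
y_j(u) = (2\pi)^{-1/2}\int g(t)e^{-iut}\alpha_t(y_j)\,dt .
$$
By Plancherel's theorem, and a shift of the contour for the second identity,
\begin{align*}
\sum_j \int y_j(u)^*a\,y_j(u)\,du &= \sum_j\int g(t)^2\,\alpha_t\left(y_j^*\alpha_{-t}(a)y_j\right)dt , \\
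\sum_j \int e^u\,y_j(u)y_j(u)^*\,du &= \int |g(t - i/2)|^2\,\alpha_t(\row(y))\,dt .
\end{align*}
Since $\int g(t)^2\|\alpha_t(h) - h\|\,dt = o(1)$, the first expression is $h + o(1)$ for $a = 1$, and it is $o(1)$ for $a = h$. The second is $o(1)$. Note also that $e^{-ius}\alpha_s(y_j(u))$ is obtained from $y_j(u)$ by replacing $g$ with $g(\,\cdot - s)$. All integrands decrease rapidly in norm. By passing to Riemann sums we get therefore finitely many $z_l \in A$ and $u_l \in \R$ such that the elements
$$
\sum_l z_l^*z_l - h, \quad \sum_l z_l^*hz_l, \quad \sum_l e^{u_l}z_lz_l^*, \quad \sum_l \left|\alpha_s(z_l) - e^{iu_ls}z_l\right|^2
$$
are all $o(1)$, the last uniformly for $|s| \leq 1$.

We next correct the frequencies. Given $u \in \R$, choose $n \geq 2$ with $ne^u > 2$, and let $m$ be the largest integer less than $ne^u$. Give the generators $s_k$ of $O_n$ the frequency $\log n$. Give the first $m$ generators $s_i'$ of $O_{m+1}$ the frequency $u + \log n$, and choose the last frequency such that there is a KMS state. The elements $t_{ik} = m^{-1/2}s_i' \otimes s_k^*$, $i \leq m$, have frequency $u$ and satisfy $\sum t_{ik}^*t_{ik} = 1$ and $\sum t_{ik}t_{ik}^* \leq 2e^{-u}$. Set $p' = p - \log 2$, and tensor each $z_l$ with such elements of frequency $p' - u_l$. With $C$ a finite tensor product of Cuntz algebras, this gives $a_1,\dots,a_N \in A \otimes C$ for which
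$$
\sum_i a_i^*a_i - h \otimes 1, \quad \sum_i a_i^*(h \otimes 1)a_i, \quad \sum_i a_ia_i^*, \quad \sum_i \left|\sigma_s(a_i) - e^{ip's}a_i\right|^2
$$
are all $o(1)$.

Let $\lambda_1,\dots,\lambda_N$ be the generators of $C^*_r(\mathbb F_N)$, and let $e_i$ be the projection onto the reduced words beginning with the $i$th generator. Given operators $b_i$, write $\sum_i b_i \otimes \lambda_i = X_1 + X_2$, where $X_1 = \sum_i b_i \otimes e_i\lambda_i$. The projections $e_i$ are mutually orthogonal, and so are the projections $\lambda_i^*(1-e_i)\lambda_i$. Hence
$$
\|X_2\|^2 \leq \Big\|\sum_i b_ib_i^*\Big\|, \qquad \Big\|X_1^*X_1 - \sum_i b_i^*b_i \otimes 1\Big\| \leq \max_i\|b_i\|^2 .
$$
Apply this with $b_i$ equal to $a_i$, $(h \otimes 1)a_i$ and $\sigma_s(a_i) - e^{ip's}a_i$. It follows that $\sum_i a_i \otimes \lambda_i$ satisfies \eqref{comp} for $h \otimes 1$ and $p'$, with errors $o(1)$. By \cite{HT} the algebra $C^*_r(\mathbb F_N)$ embeds unitally in $\prod_n M_n/\bigoplus_n M_n$. Since $A \otimes C$ is nuclear, we can therefore replace the $\lambda_i$ by unitaries in some $M_n$, with the trivial flow. Tensor the result with the two generators of $O_2$, of frequency $\log 2$, and set $C' = C \otimes M_n \otimes O_2$. We obtain $x_1,x_2 \in A \otimes C'$ with $x_1^*x_2 = 0$ which both satisfy \eqref{comp} for $h \otimes 1$ and $p$, with errors $o(1)$.

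By Corollary \ref{central} we can identify $C'$ with $D/I$ for an admissible $D \subseteq B_{\infty}$. Lift $x_1$ and $x_2$ to $A \otimes D$. By Lemma \ref{lifts} there are invariant contractions $k \geq 0$ and $v$ in $B_{\infty}$ such that $I(1-k) = 0$, $v^*v = k$ and $kv = 0$. Set
$$
x = x_1\left(1 \otimes (1-k)^{1/2}\right) + x_2(1 \otimes v) \ \in \ A \otimes B_{\infty} .
$$
Since $I(1-k)^{1/2} = 0 = Iv$, this element satisfies \eqref{comp} for $h \otimes 1$ and $p$, with errors $o(1)$. A far coordinate of its image in $(A \otimes B)_{\infty}$ does the same in $A \otimes B$. Finally map $A \otimes B$ into $A_{\infty}$ by the given homomorphism, and take a far coordinate once more.
\end{proof}

\begin{thm}\label{STABLE}
For every $\beta \neq 0$ there is a flow $\rho^{\beta}$ on $O_{\infty}$ with the following properties. Let $\alpha$ and $\gamma$ be flows on unital, separable, simple and nuclear $C^*$-algebras $A$ and $B$, each with exactly one $\beta$-KMS state. Then
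\begin{enumerate}
\item[i)] $\alpha \otimes \rho^{\beta}$ is regular at $\beta$,
\item[ii)] $\alpha \otimes \rho^{\beta}$ and $\gamma \otimes \rho^{\beta}$ are cocycle conjugate if and only if $A \otimes O_{\infty} \simeq B \otimes O_{\infty}$, and
\item[iii)] $\alpha$ is regular at $\beta$ if and only if it is cocycle conjugate to $\alpha \otimes \rho^{\beta}$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $G$ be the graph with adjacency matrix $\left(\begin{smallmatrix} 2 & 2 \\ 1 & 3\end{smallmatrix}\right)$, and set $C = C^*(G)$. Then $K_0(C) \simeq \mathbb Z$ is generated by $[1]$. By Proposition \ref{graphreg} there is a regular flow $\sigma$ on $C$. By the UCT some element of $KK(C,C)$ is the identity on $K_0$ and zero on $K_1$. Since $K_*(C) \to K_*(C_{\infty})$ is injective, Lemma \ref{honest} gives a cocycle morphism $(\pi,w)$ from $C$ to itself which acts in the same way on $K$-theory.

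Set $w^1_t = 1$ and $w^{n+1}_t = \pi(w^n_t)w_t$. Then $\pi$ intertwines the flows $\Ad w^n_t \circ \sigma_t$ and $\Ad w^{n+1}_t \circ \sigma_t$, so these define a flow on the inductive limit $C_1$ of the stationary system given by $\pi$. By the Kirchberg--Phillips theorem, $C_1 \simeq O_{\infty}$. The flow at each stage is of type $\III_1$, and the limit flow has therefore a unique KMS state. The continuous core of its von Neumann algebra is generated by an increasing sequence of factors with trace-preserving conditional expectations. Hence the core is a factor, and the limit flow is of type $\III_1$. Let $\rho^1$ be the product flow on $C_1^{\otimes \infty} \simeq O_{\infty}$, and set $\rho^{\beta}_t = \rho^1_{t/\beta}$.

Take $\beta = 1$. The algebra $A \otimes O_{\infty}$ is a Kirchberg algebra, and $\alpha \otimes \rho^1$ is of type $\III_1$. The copies of $(C,\sigma)$ in the successive tensor factors form a central sequence, so i) follows from Proposition \ref{absorb}. Then ii) follows from Theorem \ref{MAIN}. So does the `only if' part of iii), because Kirchberg algebras absorb $O_{\infty}$. A cocycle perturbation changes neither $A_{\infty}$ nor the flow on $A_{\infty} \cap A'$, so the `if' part follows from Proposition \ref{absorb}.
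\end{proof}

\begin{cor}\label{tensor}
Let $\alpha$ be a flow on $A$ which is regular at $\beta$. Let $\gamma$ be a flow with exactly one $\beta$-KMS state on a unital, separable, simple and nuclear $C^*$-algebra $B$. If $A \otimes B \simeq A$, then $\alpha \otimes \gamma$ is cocycle conjugate to $\alpha$.
\end{cor}
\begin{proof}
By iii) and ii) in Theorem \ref{STABLE}, the flows $\alpha \otimes \gamma$, $\alpha \otimes \gamma \otimes \rho^{\beta}$, $\alpha \otimes \rho^{\beta}$ and $\alpha$ are all cocycle conjugate.
\end{proof}

For instance, regular flows absorb the trivial flow on the Jiang--Su algebra, and a regular flow on $O_2$ absorbs every flow $\gamma$ as in the corollary. We do not know whether a flow of type $\III_1$ must be regular when it absorbs the trivial flow on the Jiang--Su algebra and its crossed product is simple with a unique trace up to scaling.

\section{An example}

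Consider the graphs $G_1$, $G_2$ and $G_3$ with adjacency matrices
$$
\begin{pmatrix} 2 \end{pmatrix}, \qquad \begin{pmatrix} 1 & 1 \\ 1 & 0 \end{pmatrix}, \qquad \begin{pmatrix} 2 & 1 & 0 \\ 1 & 1 & 1 \\ 0 & 1 & 1 \end{pmatrix} .
$$
All three have trivial $K_0$-group, so their $C^*$-algebras are isomorphic to $O_2$.

On $G_1$, let $F_1$ take the values $\log 3$ and $\log\frac32$, and let $F_1'$ take the values $\log 5$ and $\log\frac54$. Both functions are dense, and both flows have their KMS state at $\beta = 1$. The flows are not conjugate, because their groups of frequencies differ. On $G_2$, let $F_2$ be $\log 7$ on the loop of length one, and $\log 7$ and $-\log 6$ on the two other edges. Then $F_2$ is dense and $\beta_{F_2} = 1$. On $G_3$, take any positive dense function $F_3$, scaled such that $\beta_{F_3} = 1$.

By Theorem \ref{GRAPH} these four flows are cocycle conjugate. For $G_1$ and $G_3$ this cannot be seen from the underlying dynamical systems. The determinant of the identity minus the adjacency matrix is $-1$ for the first and $1$ for the second, so by \cite{MM} no isomorphism $C^*(G_1) \to C^*(G_3)$ preserves the diagonal subalgebras. Finally, the constant function $\log 2$ on $G_1$ also has its KMS state at $\beta = 1$, but it is not dense. Its flow is therefore not cocycle conjugate to the others.

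\end{document}
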